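\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\def\Ind#1#2{#1\setbox0=\hbox{$#1x$}\kern\wd0\hbox to 0pt{\hss$#1\mid$\hss}
\lower.9\ht0\hbox to 0pt{\hss$#1\smile$\hss}\kern\wd0}
\def\ind{\mathop{\mathpalette\Ind{}}}
\newcommand{\CM}{\mathcal M}
\newcommand{\CF}{\mathcal F}
\newcommand{\UU}{\mathbb U}
\newcommand{\CC}{\mathbb C}
\newcommand{\mfp}{\mathfrak p}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\dcl}{dcl}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\Cb}{Cb}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\st}{st}
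\newcommand{\ACF}{\mathrm{ACF}}
\newcommand{\DCF}{\mathrm{DCF}}
\newcommand{\CCM}{\mathrm{CCM}}

\title[Stable Elekes--Szab\'o with absolute exponents]{The stable Elekes--Szab\'o theorem in any codimension, with absolute exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Chernikov, Peterzil and Starchenko proved that a fiber-algebraic relation definable in a stable structure with a distal expansion either admits a power saving on grids in general position or comes from an abelian group. We extend their theorem to relations of any codimension. For algebraically and differentially closed fields of characteristic $0$ and for compact complex manifolds we prove that the saving is absolute, even for types of infinite rank. Any exponent below $1/6$ works in every codimension. In codimension one, any exponent below $1/3$ works in arity at least four, and any exponent below $1/4$ in arity three; here we also show that the two alternatives exclude each other. The absolute exponents hold in all superstable theories satisfying a form of Zilber's dichotomy, with no distality assumption.
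\end{abstract}

\maketitle

\section{Introduction}

\subsection{History, and two special cases of the main theorem}

By the sum-product theorem of Erd\H{o}s and Szemer\'edi \cite{ErSz}, a large finite set of integers cannot be nearly closed under both addition and multiplication. Elekes and R\'onyai \cite{ER} and Elekes and Szab\'o \cite{ES} found a general principle behind this. An irreducible surface in $\CC^3$ contains only $O(n^{2-\gamma})$ points of any $n\times n\times n$ grid, for some $\gamma>0$, unless it is a cylinder or becomes the graph of a group law after algebraic changes of the separate coordinates.

Bays and Breuillard \cite{BB} extended the principle to complex varieties of any codimension, with no bound on the \emph{power saving} $\gamma$ in general. Chernikov, Peterzil and Starchenko \cite{CPS} extended it, in codimension one, to stable structures with distal expansions and to $o$-minimal structures. Their exponent is computed from a cell decomposition. It tends to $0$ as the dimension grows, and no explicit value is given for differentially closed fields or compact complex manifolds.

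We remove the restriction on the codimension from the stable case of their theorem. In all three families of stable examples listed in \cite{CPS}, we also replace the exponent by an absolute constant. Here are two special cases.

\begin{thm*}[A]
Let $V\subseteq\CC^s$ be an irreducible variety of dimension $k$. Then one of the following holds.
\begin{enumerate}
\item For all $\eps>0$ and all $A_i\subseteq\CC$ with $|A_i|\le n$ we have
\[|V\cap(A_1\times\dots\times A_s)|=O_{V,\eps}\big(n^{k-1/6+\eps}\big).\]
\item $V$ is in coordinate-wise correspondence, in the sense of \cite{BB}, with a connected algebraic subgroup of a product of $s$ one-dimensional algebraic groups.
\end{enumerate}
\end{thm*}

\begin{thm*}[B]
Let $K$ be an $\aleph_1$-saturated differentially closed field of characteristic $0$ with $m\ge0$ commuting derivations. Let $s\geq3$, let $X_1,\dots,X_s$ be infinite irreducible Kolchin closed sets, and let $Q\subseteq\prod X_i$ be a definable relation whose projection to any $s-1$ coordinates is finite-to-one. Put $\gamma=\frac13$ if $s\ge4$ and $\gamma=\frac14$ if $s=3$. Then exactly one of the following holds.
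\begin{enumerate}
\item For every $\eps>0$ there is $D$ such that, for every $\nu$,
\[|Q\cap(A_1\times\dots\times A_s)|=O_{Q,\eps,\nu}\big(n^{s-1-\gamma+\eps}\big)\]
whenever $A_i\subseteq X_i$, $|A_i|\le n$, and every differential polynomial of order and degree at most $D$ that does not vanish on $X_i$ has at most $\nu$ zeros in $A_i$.
\item $Q$ is in a generic correspondence with a commutative differential algebraic group.
\end{enumerate}
\end{thm*}

\begin{rem}
Theorem (A) gives an explicit gap, independent of $s$ and $k$, in the one-dimensional theorem of \cite{BB}, where the existence of a gap is left open. In Theorem (B) the sets $X_i$ may have infinite transcendence degree. Explicit bounds for differentially closed fields are requested in \cite[Section 2]{CPS}, and Theorem (B) supplies them for the Elekes--Szab\'o problem.
\end{rem}

\subsection{The Elekes--Szab\'o principle}

Throughout, $T=T^{\mathrm{eq}}$ is a complete stable theory in a language $\mathcal L$, and $\CM$ is an $|\mathcal L|^+$-saturated model. We use the forking calculus of \cite{Pil96}. Fix definable sets $X_1,\dots,X_s$ and non-algebraic types $\mfp_i\in S(\CM)$ containing $X_i$. For $I\subseteq[s]$ let $\mfp_I=\bigotimes_{i\in I}\mfp_i$.

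\subsubsection{Grids in general position}
An \emph{$n$-grid} is a product $\bar A=\prod A_i$ with $A_i\subseteq X_i$ and $|A_i|\le n$. Let $\bar\CF=(\CF_1,\dots,\CF_s)$, where $\CF_i$ is a definable family of subsets of $X_i$. The grid is in \emph{$(\bar\CF,\nu)$-general position} if $|A_i\cap F|\le\nu$ for all $i$ and all $F\in\CF_i$ with $F\notin\mfp_i$.

\begin{defn}
Let $Q\subseteq\prod X_i$ be definable.
\begin{enumerate}
\item $Q$ is \emph{$k$-algebraic} if, for every $I\subseteq[s]$ of size $k$, the fiber of $Q$ over a realization of $\mfp_I$ is finite (possibly empty). It is \emph{fiber-algebraic} if its projection to any $s-1$ coordinates is finite-to-one; we then take $k=s-1$.
\item A $k$-algebraic $Q$ admits \emph{$\gamma$-power saving} if there is $\bar\CF$ such that, for every $\nu$, we have $|Q\cap\bar A|=O_\nu(n^{k-\gamma})$ on all $n$-grids in $(\bar\CF,\nu)$-general position.
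\end{enumerate}
\end{defn}

The bound with $\gamma=0$ always holds \cite[Section 5.3]{CPS}. If the $X_i$ are irreducible varieties of dimension $d$ with their generic types, then every subvariety of dimension $kd$ is $k$-algebraic.

\subsubsection{Generic correspondence with groups}
In the next definition $B$ is an algebraically closed parameter set over which $Q$ and the $\mfp_i$ are definable. Groups are type-definable over $B$, and genericity, independence and inter-algebraicity are taken over $B$.

\begin{defn}
\begin{enumerate}
\item A fiber-algebraic $Q$ is in a \emph{generic correspondence} with a connected abelian group $G$ if, for some $B$, there are $\bar a\in Q$ with $a_i\models\mfp_i|_B$, and $g_1,\dots,g_s\in G$ with sum $0$, such that $g_1,\dots,g_{s-1}$ are independent generics and each $g_i$ is inter-algebraic with $a_i$.
\item A $k$-algebraic $Q$ is of \emph{group type} if, for some $B$, there are $\bar a\in Q$ with $a_I\models\mfp_I|_B$ for some $I$ of size $k$, and a partition $[s]=S_0\sqcup\dots\sqcup S_t$, such that:
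\begin{itemize}
\item the tuples $a_{S_0},\dots,a_{S_t}$ are independent;
\item for each $j\ge1$ the entries of $a_{S_j}$ are pairwise inter-algebraic;
\item there are connected abelian groups $G_i$ for $i\in S_0$, and a generic $(g_i)_{i\in S_0}$ of a connected subgroup of $\prod_{i\in S_0}G_i$, with each $g_i$ inter-algebraic with $a_i$.
\end{itemize}
\end{enumerate}
\end{defn}

By local character and saturation, such data in an elementary extension can be moved into $\CM$ with $|B|\le|\mathcal L|$. The blocks $S_j$ with $j\geq1$ account for coordinates that are constant or occur in no relation of arity above two.

\subsubsection{Previously known cases}
The following are closest to our results.
\begin{enumerate}
\item For one-dimensional $X_i$ over $\CC$, Raz, Sharir and de Zeeuw obtained $\gamma=\frac16$ for $s=3$ \cite{RSZ3} and $\gamma=\frac13$ for $s=4$ \cite{RSZ4}. For real grids and $s=3$, Solymosi and Zahl obtained $\gamma=\frac27$ \cite{SZ}.
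\item Bays and Breuillard \cite{BB} treat complex varieties of any dimension and codimension. Their exponent is explicit only for $s=3$, where they save $N^{1/16}$ on sets of size $N^d$ in dimension $d$. For sets of small doubling in one-dimensional groups see also \cite{HMS}.
\item Chernikov and Starchenko \cite{CS} treat $s=3$ in strongly minimal structures with distal expansions.
\item Theorem (C.1) of \cite{CPS} treats fiber-algebraic relations in stable structures with distal expansions. For complex varieties of dimension $d$ it gives $\gamma=\frac1{16d-5}$ if $s\ge4$, and half of this if $s=3$.
\end{enumerate}

\subsection{Main theorem}

We write $\DCF_{0,m}$ for the theory of differentially closed fields of characteristic $0$ with $m$ commuting derivations, so that $\DCF_{0,0}=\ACF_0$. A \emph{pure field} in $\CM$ is a definable set whose induced structure is that of a model of some $\DCF_{0,m}$, $m\geq0$, with parameters.

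\begin{defn}
A type $\mfp\in S(\CM)$ is \emph{tame} if, for $a\models\mfp$, some element of $\acl(\CM a)\setminus\CM$ is almost internal over $\CM$ to a pure field or to a locally modular minimal type over $\CM$.
\end{defn}

Every non-algebraic type in $\DCF_{0,m}$ is tame. A non-algebraic type of finite $U$-rank is non-orthogonal to a minimal type. So it is tame as soon as every minimal type is locally modular or non-orthogonal to a pure field. This form of Zilber's dichotomy holds in the theory $\CCM$ of compact complex manifolds, where the field is the affine line \cite{Moo,Pil02}.

\begin{thm*}[C]
Let $Q\subseteq\prod X_i$ be definable and $k$-algebraic.
\begin{enumerate}
\item If $\CM$ has a distal expansion, then $Q$ admits $\gamma$-power saving for some $\gamma>0$, or $Q$ is of group type.
\item If $T$ is superstable and the $\mfp_i$ are tame, then $Q$ admits $\gamma$-power saving for every $\gamma<\frac16$, or $Q$ is of group type.
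\item Suppose that $T$ is superstable, the $\mfp_i$ are tame, $s\geq3$ and $Q$ is fiber-algebraic. Then either $Q$ admits $\gamma$-power saving for every $\gamma<\frac13$ if $s\ge4$ and every $\gamma<\frac14$ if $s=3$, or $Q$ is in a generic correspondence with an abelian group.
\item If $s\geq3$ and a fiber-algebraic $Q$ is in a generic correspondence with a divisible abelian group, then $Q$ admits no power saving. In $\ACF_0$, $\DCF_{0,m}$ and $\CCM$, exactly one alternative of \textup{(3)} holds.
\end{enumerate}
\end{thm*}

\begin{rem}
In \cite[Section 5]{CPS} the two alternatives are expected to overlap for complex varieties of higher dimension. Part (4) shows that they do not.
\end{rem}

\begin{rem}
We do not obtain an absolute exponent under the hypothesis of (1) alone, and we do not improve the $o$-minimal half of \cite{CPS}. Nor do we claim that our constants are optimal. The surface $z=x+(x-y)^2$ of \cite{MRWZ} shows that $\gamma>\frac12$ is impossible.
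\end{rem}

\subsection{Outline of the paper}

Section \ref{sec:quad} studies relations in four variables, regarded as incidence relations between ``points'' and ``lines''. It refines the dichotomy of \cite[Theorem (G)]{CPS}. In any stable theory, counting alone gives the saving $\frac12$ unless the relation is group-like or behaves generically like a projective plane.

Section \ref{sec:inc} bounds incidences in such planes. The main result is a Szemer\'edi--Trotter inequality with exponent $\frac43$ over differential fields, in any rank. We apply the polynomial partitioning of Guth and Katz \cite{GK}, iterated with bounded degree as in \cite{ST,FPSSZ}, to high prolongations. The relation does not stay fiber-algebraic on any finite prolongation, but the error is of lower order by Kolchin's dimension polynomial. For $s=3$ we combine this with the proximity idea of Solymosi and Zahl \cite{SZ}.

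Section \ref{sec:group} passes to arbitrary arity and codimension. Gluing two minimal dependencies along a common coordinate gives a relation of codimension one, at the cost of a factor $2$ in the exponent. Applying the group reconstruction theorem of \cite{CPS} to these relations shows that all dependencies use the same groups. Section \ref{sec:main} proves Theorems (A), (B) and (C).

\section{Coarse dimension and quadrangles}\label{sec:quad}

\subsection{Coarse dimension}
We use Hrushovski's coarse pseudofinite dimension \cite{Hru}, as in \cite{BB}. Let $\UU=(V_\alpha,\in,\prec)$, where $\alpha$ is a large limit ordinal with $\CM\in V_\alpha$ and $\prec$ is a well-ordering. Let $\UU^*\succ\UU$ be a monster model. It contains a monster model $\CM^*$ of $T$. Fix an infinite integer $n\in\UU^*$.

A \emph{base} is a small $\UU_0\prec\UU^*$ containing $\UU$ and $n$. It determines a model $\CM_0=\CM^*\cap\UU_0$ of $T$. Thanks to the well-ordering, the definable closure of a base and finitely many elements is again a base.

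We always work over a base. The symbols $\acl$, $\dcl$, $\Cb$ and $\ind$ refer to $T$ and are taken over $\CM_0$. For a finite tuple $a$ and a small set $C$ in $\UU^*$, put
\[\delta(a/C)=\inf_S\ \st(\log_n|S|),\]
where $S$ ranges over the internally finite sets that contain $a$ and are definable in $\UU^*$ over $\UU_0C$. We use the following standard properties; see \cite[Section 2]{Hru} and \cite[Section 2]{BB}.
\begin{itemize}
\item $\delta(ab/C)=\delta(a/bC)+\delta(b/C)$, and $\delta(a/C)$ decreases as $C$ grows.
\item An internally finite $S$ definable over $C$ contains some $a$ with $\delta(a/C)=\st\log_n|S|$.
\item For any small $D$ there is $a'$ with the same $\UU^*$-type as $a$ over $\UU_0C$ and with $\delta(a'/CD)=\delta(a/C)$. When $D$ contains all tuples chosen so far, we call $a'$ a \emph{$\delta$-independent copy} of $a$ over $C$.
\end{itemize}
Because of the well-ordering, elements of $\acl(C)$ are definable over $C$ in $\UU^*$. Hence they have $\delta=0$ over $C$, and a copy over $C$ is a conjugate over $\acl(C)$ in the sense of $T$. An \emph{independent conjugate} of $a$ over $C$ is an $a'$ with $\tp(a'/\acl(C))=\tp(a/\acl(C))$ and $a'\ind_Ca$.

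\subsection{General points}

\begin{defn}
A tuple $a$ from $\CM^*$ is \emph{general} if $\delta(a)\le1$ and, for every small $C\subseteq\CM^*$, $\delta(a/C)>0$ implies $a\ind C$.
\end{defn}

Copies of general tuples are general, and general tuples remain so over a larger base.

\begin{lem}\label{lem:gen}
If $b_1,\dots,b_r$ are general and $\delta(b_1\dots b_r/C)>r-1$, then the $b_i$ are non-algebraic and independent, and $b_1\dots b_r\ind C$.
\end{lem}
\begin{proof}
Each term of the sum $\sum_i\delta(b_i/Cb_1\dots b_{i-1})$ is at most $1$, so each is positive.
\end{proof}

\begin{lem}\label{lem:limit}
If a $k$-algebraic $Q$ does not admit $\gamma$-power saving, then for suitable $n$ and a suitable base there is $\bar a\in Q(\CM^*)$ with $\delta(\bar a)\ge k-\gamma$, such that every $a_i$ is general and realizes $\mfp_i|_{\CM_0}$ if $\delta(a_i)>0$. If $Q$ admits no power saving, we can achieve $\delta(\bar a)\geq k$.
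\end{lem}
\begin{proof}
For each $\bar\CF$ there is $\nu$ such that, for arbitrarily large $n$, some $n$-grid in $(\bar\CF,\nu)$-general position contains at least $n^{k-\gamma}$ points of $Q$. By saturation we find an infinite $n$ and an internal $n$-grid $\bar A$ with $|Q\cap\bar A|\ge n^{k-\gamma}$ such that $|A_i\cap F|\le n^\eta$ for every standard $\eta>0$ and every $\CM^*$-definable $F\notin\mfp_i|_{\CM^*}$. Here we use that $\mfp_i$ is definable. In the last case of the lemma we require this for all standard $\gamma>0$ at once.

Put $\bar A$ in the base and choose $\bar a\in Q\cap\bar A$ of maximal $\delta$. If $a_i$ does not realize $\mfp_i|_{\CM_0C}$, it lies in such an $F$ defined over $\CM_0C$, and so $\delta(a_i/C)=0$.
\end{proof}

\subsection{Flat and planar splits}
As in \cite{CPS}, an \emph{$r$-gon} is a tuple of $r\geq3$ non-algebraic entries, any $r-1$ of which are independent and each of which is algebraic over the others. It is \emph{general} if its entries are. We speak of triangles and quadrangles when $r=3,4$.

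A \emph{split} $(u,v)$ of an $r$-gon, $r\geq 4$, divides it into a pair $u$ and the remaining entries $v$. The split is \emph{flat} if
\[u\ind_{\acl(u)\cap\acl(v)}v,\]
or equivalently if $\Cb(u/\acl(v))\subseteq\acl(u)$. The $r$-gon is \emph{abelian} if all its splits are flat.

\begin{defn}
Let $(u,v)$ be a split of a quadrangle. A \emph{twin} of $u$ is an independent conjugate $u'$ of $u$ over $v$, and twins $v'$ of $v$ are defined symmetrically. The split is \emph{planar} if $u\ind u'$ and $v\ind v'$.
\end{defn}

Thus in a planar split two generic points lie on a line and two generic lines meet. In that case $\acl(u)\cap\acl(v)\subseteq\acl(u)\cap\acl(u')=\CM_0$. Since $u$ and $v$ are dependent, a planar split is not flat. Both notions are unchanged if we replace entries by inter-algebraic ones, or add parameters independent from the quadrangle.

\begin{lem}\label{lem:kst}
Let $(u,v)$ be a non-flat split of a general quadrangle, and let $e$ be a finite tuple from $\UU^*$ with $\delta(u/ve)>0$. Let $u'$ be a $\delta$-independent copy of $u$ over $ve$. Then $u'$ is a twin of $u$, and
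\[\delta(uu'/e)=2\delta(uv/e)-\delta(v/e),\qquad 2\delta(v/ue)\le\delta(v/e).\]
\end{lem}
\begin{proof}
Write $u=a_1a_2$ and $v=a_3a_4$. As $a_2'\in\acl(a_1'v)$, we have $\delta(a_1'/uv)>0$. Hence $a_1'\ind uv$, and $u'$ is a twin.

Suppose that $\delta(v/uu')>0$. Then $\delta(a_3/uu')>0$, so $a_3\ind uu'$. Since $v\in\acl(ua_3)\cap\acl(u'a_3)$, we get $v\ind_uu'$ and $v\ind_{u'}u$. Therefore
\[\Cb(v/\acl(uu'))\subseteq\acl(u)\cap\acl(u')\subseteq\acl(v),\]
and the split is flat, a contradiction. So $\delta(v/uu')=0$, and
\[2\delta(u/e)\geq\delta(uu'/e)=\delta(uu'v/e)=2\delta(uv/e)-\delta(v/e).\]
Rearranging gives the inequality.
\end{proof}

\begin{prop}\label{prop:tri}
In a general quadrangle with $\delta>\frac52$, every split is flat or planar.
\end{prop}
\begin{proof}
Let $(u,v)$ be non-flat. We have $\delta(v)\le2$ and so $\delta(u/v)>0$. Lemma \ref{lem:kst} with empty $e$ gives a twin with $\delta(uu')>3$, and then $u\ind u'$ by Lemma \ref{lem:gen}. The same argument applies to $v$.
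\end{proof}

\section{Incidence bounds}\label{sec:inc}

\subsection{Distal expansions}
A set $E_y$ \emph{crosses} a set $\Omega$ if both $\Omega\cap E_y$ and $\Omega\setminus E_y$ are non-empty.

\begin{fact}[{\cite[Fact 2.9, Theorem 3.2]{CGS}}]\label{fact:cut}
Let $E\subseteq X\times Y$ be definable in a distal structure. There are constants $c,t\geq1$ such that for every finite $V\subseteq Y$ and $1<r<|V|$, the set $X$ is covered by at most $cr^t$ sets, each crossed by $E_y$ for at most $|V|/r$ elements $y\in V$.
\end{fact}

\begin{prop}\label{prop:distal}
If $\CM$ has a distal expansion, then every general quadrangle with $\delta=3$ is abelian.
\end{prop}
\begin{proof}
Suppose that $(u,v)$ is a non-flat split, with $u=a_1a_2$. We have $\delta(u)=\delta(v)=2$ and $\delta(u/v)=\delta(v/u)=1$. Choose a formula $E(x_1x_2;y)$ in $\tp(uv/\CM_0)$ that allows only boundedly many $x_2$ for each $(x_1,y)$. Take $t$ from Fact \ref{fact:cut}, counting the parameters of $E$ among the variables $y$, and put $\tau=1/(2t)$.

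Choose a definable $V\ni v$ with $|V|\le n^{2+\tau/2}$ and a definable cover as in Fact \ref{fact:cut} with $r=n^\tau$. Let $e$ be the first member of the cover containing $u$. Then $\delta(e/u)=0$ and $\delta(e)\le\frac12$, so $\delta(u/e)\ge\frac32$ and $\delta(u/ve)\geq\frac12$.

If $e\subseteq E_v$, then $e\subseteq E_y$ for some $y$ definable from $e$, which gives $\delta(u/e)\le\delta(a_1)\le1$. So $E_v$ crosses $e$, and $\delta(v/e)\le2-\tau/2$. But Lemma \ref{lem:kst} gives $\delta(v/e)\ge2\delta(v/ue)=2$.
\end{proof}

\subsection{A partition lemma}
Let $R\in\UU$ be a real closed field, $R^*$ its extension in $\UU^*$, and $R_0=R^*\cap\UU_0$. In this subsection $\td$ is transcendence degree over $R_0$, and components are semialgebraically connected components.

\begin{fact}\label{fact:poly}
\begin{enumerate}
\item \cite[Theorem 4.1]{GK} For finite $Y\subseteq R^d$ and $\Lambda\ge1$ there is a non-zero polynomial $P$ of degree $O_d(\Lambda^{1/d})$ such that each component of $\{P\ne0\}$ contains at most $|Y|/\Lambda$ points of $Y$.
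\item \cite[Theorem 1.1]{BaBa} If $W\subseteq R^d$ is an algebraic set of dimension at most $j$, defined by polynomials of degree at most $D_0$, and $\deg P\le D$ with $D\geq1$, then $W\cap\{P\neq0\}$ has $O_{d,D_0}(D^j)$ components.
\end{enumerate}
\end{fact}

Part (1) is proved over $\mathbb R$, and passes to $R$ because it is first-order for fixed $|Y|$ and $\Lambda$.

\begin{lem}\label{lem:part}
Let $x_1,\dots,x_q,z$ be finite tuples from $R^*$ of finite $\delta$, and let $\beta,\theta>0$. Assume that whenever $c_1,\dots,c_q$ are finite tuples from $R^*$ with $\delta(c_i/x_i)=0$ and $\delta(c_1\dots c_q/z)<\beta$, the numbers $d_i=\td(x_i/c_i)$ are positive and
\begin{equation}\label{eq:hyp}
\td(x_1\dots x_q/zc_1\dots c_q)\le\theta\min_id_i .
\end{equation}
Then for every $0<\tau<\beta/\theta$ there are finite tuples $e_1,\dots,e_q$ from $\UU^*$ with
\[\delta(e_i/x_i)=0,\qquad\delta(e_i)\ge\tau,\qquad\delta(e_1\dots e_q/z)<\beta.\]
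\end{lem}
\begin{proof}
Choose $\theta'>\theta$ and $\tau'>\tau$ with $\theta'\tau'<\beta$. Put $N=1+\sum_i\td(x_i)$ and $\eta=(\tau'-\tau)/N$. We proceed in rounds. After $j$ rounds we have $\sigma\in[0,\tau']$, tuples $e_i$, and tuples $c_i$ from $R^*$ definable from $e_i$, such that
\begin{equation}\label{eq:inv}
\delta(e_i/x_i)=0,\qquad\delta(e_i)\ge\sigma-j\eta,\qquad\delta(\bar e/z)\le\theta'\sigma.
\end{equation}
We start with empty tuples and $\sigma=0$, and stop when $\sigma=\tau'$.

By \eqref{eq:inv} the hypothesis applies to the $c_i$. Let $y_i$ be a subtuple of $x_i$ of length $d_i$ that is algebraically independent over $R_0(c_i)$. By \eqref{eq:hyp}, the point $(y_1,\dots,y_q)$ lies on an algebraic set $W$ of dimension at most $\theta\min d_i$, defined over $R_0(z\bar c)$ by polynomials of standard degree. Choose $S_i\subseteq(R^*)^{d_i}$ containing $y_i$ and definable from $e_i$, with $\log_n|S_i|<\delta(y_i/e_i)+\eta$.

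Fix a large standard $\Lambda$, and build an internal tree of subsets of $S_i$ with root $S_i$. For a node $Y$, let $P_Y$ be the first polynomial as in Fact \ref{fact:poly}(1). The children of $Y$ are its non-empty intersections with the components of $\{P_Y\ne0\}$. A node of depth $\ell$ has at most $|S_i|\Lambda^{-\ell}$ elements.

Call a tuple of nodes $(Y_1,\dots,Y_q)$ of equal depth, one from each tree, \emph{active} if $\prod Y_i$ meets $W$. The parents of an active tuple form an active tuple. Apply Fact \ref{fact:poly}(2) to $W$ and the product of the $P_{Y_i}$, each in its own variables. This product has degree $O(\Lambda^{1/\min d_i})$. So an active tuple has $O(\Lambda^\theta)$ active tuples of children, which is at most $\Lambda^{\theta'}$ for large $\Lambda$. Hence there are at most $\Lambda^{\theta'\ell}$ active tuples of depth $\ell$.

Follow all the $y_i$ down their trees to the first depth $\ell$ at which either $\ell\log_n\Lambda\ge\tau'-\sigma$, or $P_{Y_i}(y_i)=0$ for some $i$, where $Y_i$ is the node containing $y_i$. Put $f_i=(\ell,Y_i)$ and $\sigma_1=\st(\ell\log_n\Lambda)$. Since $\ell=O(\log n)$, we have $\delta(\ell)=0$, and so $\delta(f_i/x_ie_i)=0$. The size of $Y_i$ gives $\delta(y_i/e_if_i)\le\delta(y_i/e_i)+\eta-\sigma_1$, whence $\delta(f_i/e_i)\ge\sigma_1-\eta$. The tuple $(Y_1,\dots,Y_q)$ is active, so $\delta(\bar f/z\bar e)\le\theta'\sigma_1$.

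Append $f_i$ to $e_i$, append the coefficients of $P_{Y_i}$ to $c_i$, and replace $\sigma$ by $\sigma+\sigma_1$. This preserves \eqref{eq:inv} with $j+1$ in place of $j$. Either $\sigma$ has reached $\tau'$, or some $d_i$ has dropped. So we stop after at most $N$ rounds, and \eqref{eq:inv} gives the conclusion.
\end{proof}

\subsection{Differentially closed fields}\label{sec:dcf}
In this subsection $\CM=K$ is a model of $\DCF_{0,m}$, $m\ge0$, and $K_0$ is the field $\CM_0$. Choose a real closed $R\subseteq K$ with $K=R(\sqrt{-1})$; it need not be compatible with the derivations. For a tuple $x$ from $K^*$, let $x^\dagger$ be its complex conjugate and $\hat x$ the tuple of its real and imaginary parts. Thus $K_0(\hat x)=K_0(x,x^\dagger)$. We write $\td$ for transcendence degree over $K_0$. On tuples from $R^*$ this agrees with the previous notation.

\begin{lem}\label{lem:prol}
Let $a,b$ be non-algebraic tuples that are inter-algebraic over a finite tuple $w$, and let $\eps>0$. There are finite tuples $x,y,z$ from $\dcl(a)$, $\dcl(b)$, $\dcl(w)$, respectively, with $\td(x),\td(y)>0$ and
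\[\td(y/xz)\le\eps\td(x),\qquad\td(x/yz)\le\eps\td(y).\]
\end{lem}
\begin{proof}
Let $\nabla^ja$ list the derivatives of $a$ of order at most $j$. The function $\omega_a(j)=\td(\nabla^ja)$ is positive, and is a polynomial for large $j$ \cite[Chapter II]{Kol}. Choose $j_0$ such that $b$ is algebraic over the field $K_0(\nabla^{j_0}a,\nabla^{j_0}w)$, and likewise with $a$ and $b$ exchanged. Differentiating, we see that $\nabla^jb$ is algebraic over $K_0(\nabla^{j+j_0}a,\nabla^{j+j_0}w)$. Put $x=\nabla^ja$, $y=\nabla^jb$ and $z=\nabla^{j+j_0}w$. For large $j$,
\[\td(y/xz)\le\omega_a(j+j_0)-\omega_a(j)\le\eps\,\omega_a(j).\]
The other inequality is symmetric.
\end{proof}

The next proposition is our Szemer\'edi--Trotter theorem.

\begin{prop}\label{prop:st}
Let $(u,v)$ be a planar split of a general quadrangle, with $\delta(u/v)>0$ and $\delta(v/u)>0$. Then
\[3\delta(uv)\le2\delta(u)+2\delta(v).\]
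\end{prop}
\begin{proof}
Let $\beta=\delta(u/v)$ and $\eps>0$. Apply Lemma \ref{lem:prol} to the two entries of $u$, with $w=v$, and concatenate the first two tuples it provides. Since the entries of $u$ are independent, we get $x$ from $\dcl(u)$ and $z$ from $\dcl(v)$ with
\begin{equation}\label{eq:half}
d:=\td(x)>0,\qquad2\td(x/z)\le(1+\eps)d.
\end{equation}
We check the hypothesis of Lemma \ref{lem:part} for $q=1$, the tuples $\hat x,\hat z$, and $\theta=\frac12+\eps$. Let $c$ be a tuple from $R^*$ with $\delta(c/\hat x)=0$ and $\delta(c/\hat z)<\beta$. Then $\delta(u/vc)>0$ and $\delta(v/uc\hat x)=\delta(v/u)>0$. As the quadrangle is general,
\begin{equation}\label{eq:indep}
u\ind_vc\qquad\text{and}\qquad v\ind_uc\hat x.
\end{equation}

\emph{Step 1: $D:=\td(\hat x/c)\ge d$.} By \eqref{eq:indep} and planarity, $\Cb(c/\acl(uv))$ lies in $\acl(u)\cap\acl(v)=K_0$. So $c\ind u$, and $D\ge\td(x/c)=d$.

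\emph{Step 2: two generic lines through $\hat x$ almost determine it.} Let $L$ be the algebraic closure of the field $K_0(c,\hat x)$, and let $Z$ be the locus of $\hat z$ over $L$. Choose $\zeta$ such that $(\hat z,\zeta)$ is generic in $Z\times Z$ over $L$. We claim that
\begin{equation}\label{eq:two}
\td(\hat x/\hat z\zeta)\le2\eps d.
\end{equation}
The linear maps sending $\hat z$ to $z$ and to $z^\dagger$ send $\zeta$ to tuples $z'$ and $z''$. Then $(z,z')$ is generic over $L$ in $Z_1\times Z_1$, where $Z_1$ is the locus of $z$ over $L$.

Let $v_1$ be an independent conjugate of $v$ over $uc\hat x$, and let $z_1$ be the corresponding conjugate of $z$. By \eqref{eq:indep}, $v_1$ is a twin of $v$. So $v\ind v_1$ and $\td(zz_1)=2\td(z)$. The point $(z,z_1)$ lies on $Z_1\times Z_1$, so it is a specialization of $(z,z')$. Hence $\td(zz')=2\td(z)$ as well. Submodularity and \eqref{eq:half} now give
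\[\td(x/zz')\le\td(xz)+\td(xz')-d-2\td(z)=2\td(x/z)-d\le\eps d.\]
Complex conjugation preserves $K_0$ and $L$, and $(z^\dagger,z'')$ is generic over $L$ in the conjugate of $Z_1\times Z_1$. So $\td(x^\dagger/z^\dagger z'')\le\eps d$ too. This proves \eqref{eq:two}.

\emph{Step 3: the inequality \eqref{eq:hyp}.} By the choice of $\zeta$ and \eqref{eq:two},
\[2\td(\hat x\hat z/c)-D=\td(\hat x\hat z\zeta/c)\le2\td(\hat z/c)+2\eps d.\]
With Step 1 this gives $\td(\hat x/\hat zc)\le(\frac12+\eps)D$, as required.

As $\eps$ was arbitrary, for any $0<\tau<2\beta$ Lemma \ref{lem:part} gives $e$ with $\delta(e/u)=0$, $\delta(e)\ge\tau$ and $\delta(e/v)<\beta$. Then $\delta(u/ve)>0$, and Lemma \ref{lem:kst} yields
\[2\delta(v/u)=2\delta(v/ue)\le\delta(v/e)=\delta(v)+\delta(e/v)-\delta(e)\le\delta(v)+\beta-\tau.\]
Letting $\tau\to2\beta$ we get $2\delta(v/u)+\delta(u/v)\le\delta(v)$, which is the assertion.
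\end{proof}

We turn to triangles. In any stable theory, let $(a,b,w)$ be a triangle and $a'b'$ an independent conjugate of $ab$ over $w$. Then $(a,a',b,b')$ is a quadrangle, which we call the \emph{double} of the triangle. Its type is uniquely determined, and its split $(ab,a'b')$ is flat.

\begin{fact}[\cite{Pil97}]\label{fact:embed}
A connected group definable in $\DCF_{0,m}$ embeds definably in an algebraic group.
\end{fact}

The proof works for every $m$. The group law on infinite prolongations is rational, so Pillay's version of Weil's theorem embeds the group in a pro-algebraic group. The descending chain condition then gives an embedding at a finite level.

\begin{prop}\label{prop:triangle}
Let $(a,b,w)$ be a general triangle with double $(a,a',b,b')$.
\begin{enumerate}
\item If $(aa',bb')$ is planar, then $\delta(abw)\le\frac{12}7$.
\item If $(aa',bb')$ is flat, then $(ab',a'b)$ is not planar.
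\end{enumerate}
\end{prop}
\begin{proof}
(1) Suppose that $\delta(abw)=2-\kappa$ with $\kappa<\frac27$, and let $\beta=\delta(ab/w)\ge1-\kappa$. Take $x,y,z$ from Lemma \ref{lem:prol}. We check the hypothesis of Lemma \ref{lem:part} for $q=2$, the tuples $\hat x,\hat y,\hat z$, and $\theta=1+2\eps$.

If $\delta(c_1c_2/\hat z)<\beta$, then $\delta(ab/wc_1c_2)>0$. So $a\ind c_1$, and $d_1=\td(\hat x/c_1)\ge\td(x)>0$. Lemma \ref{lem:prol} and complex conjugation give $\td(\hat y/\hat x\hat z)\le2\eps\td(x)$. Hence $\td(\hat x\hat y/\hat zc_1c_2)\le(1+2\eps)d_1$. The same holds with $d_2$.

Thus for any $\tau$ with $\kappa<\tau<1-\kappa$ there are $e_1,e_2$ with
\[\delta(e_1/a)=\delta(e_2/b)=0,\qquad\delta(e_i)\ge\tau,\qquad\delta(ab/we_1e_2)>0.\]
Take $a'b'$ to be a $\delta$-independent copy of $ab$ over $we_1e_2$. Then $\delta(a'/abw)>0$, so $(a,a',b,b')$ is the double. Moreover
\[\delta(aa')\le\delta(e_1)+2\delta(a/e_1)=2\delta(a)-\delta(e_1)\le2-\tau,\]
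and likewise $\delta(bb')\le2-\tau$, while $\delta(aa'bb')\ge2-\kappa>2-\tau$. So Proposition \ref{prop:st} applies and gives $3(2-\kappa)\le4(2-\tau)$. Letting $\tau\to1-\kappa$ we obtain $\kappa\ge\frac27$, a contradiction.

(2) By $\omega$-stability there is a finite $\xi$ with $\acl(\xi)=\acl(aa')\cap\acl(bb')$. It is independent from each of $a,a',b,b'$. Flatness then shows that $(a,a',\xi)$ and $(b,b',\xi)$ are triangles. Together with $(a,b,w)$ and $(a',b',w)$ these are the four lines of a complete quadrilateral.

Each of the six points is independent from each line not containing it. For $a,a',b,b'$ this holds because they form a quadrangle. For $\xi$ and the line $(a,b,w)$ it follows from $a'\ind ab$, $\xi\in\acl(aa')$ and $\xi\ind a$; the remaining cases are symmetric. So we have a group configuration. By Hrushovski's theorem \cite[Theorem 6.1]{Bays}, after adding independent parameters, $(a,b,w)$ is entrywise inter-algebraic with $(g,h,gh)$, where $g,h$ are independent generics of an infinite connected definable group $G$.

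The double becomes $(g,g',h,h')$ with $gh=g'h'$. A twin $(g_1,h_1')$ of $(g,h')$ over $(g',h)$ satisfies $g_1h=g'h_1'$, and therefore
\[g_1^{-1}g=h\,(h_1'^{-1}h')\,h^{-1}.\]
If the split were planar, $g_1^{-1}g$ and $h_1'^{-1}h'$ would be independent generics of $G$ that are conjugate. By Fact \ref{fact:embed}, $G$ is Zariski dense in a connected algebraic group $H$ of positive dimension. So $H$ would have a dense conjugacy class, and its generic element would have finite centralizer. This is impossible, since in characteristic $0$ the generic element has infinite order.
\end{proof}

\subsection{Tame types}
We return to an arbitrary $T$. Call an element \emph{tame} if its type over $\CM_0$ is the non-forking extension of a tame type.

\begin{prop}\label{prop:tame}
Assume that $T$ is superstable.
\begin{enumerate}
\item A general quadrangle with tame entries and $\delta>\frac83$ is abelian.
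\item The double of a general triangle with tame entries and $\delta>\frac74$ is abelian.
\end{enumerate}
\end{prop}
\begin{proof}
Let $(a_1,\dots,a_r)$ be the given polygon. In (2) we form the double using a $\delta$-independent copy over $a_3$, so that it has $\delta>2\cdot\frac74-1=\frac52$. By Proposition \ref{prop:tri}, it suffices in both cases to exclude planar splits.

Let $\Sigma$ be the pure field or minimal type witnessing that $a_1$ is tame. For a finite tuple $a$, superstability gives a finite almost $\Sigma$-internal tuple $\ell(a)$ in $\acl(a)$ over which all almost $\Sigma$-internal elements of $\acl(a)$ are algebraic. We use the following standard observation:
\begin{equation}\label{eq:int}
\text{if $a\ind w$ and $c\in\acl(aw)$ is almost $\Sigma$-internal, then $c\in\acl(\ell(a)w)$.}
\end{equation}
Indeed, $\xi=\Cb(wc/\acl(a))$ is definable from a Morley sequence $(w_jc_j)_j$ over $\acl(a)$, and $(w_j)_j\ind a$. So $\xi$ is almost $\Sigma$-internal, and $c\in\acl(\xi w)$.

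Put $b_i=\ell(a_i)$. Repeated use of \eqref{eq:int} shows that each $b_i$ is algebraic over the other $b_j$. Any $r-1$ of them are independent and $b_1$ is non-algebraic, so all are non-algebraic and $\bar b$ is an $r$-gon. It is general because $b_i\in\acl(a_i)$. Since $a_i$ forks with $b_i$, we have $\delta(a_i/b_i)=0$, and so $\delta(\bar b)=\delta(\bar a)$.

Replacing each entry by its $\ell$ takes the double of $\bar a$ to the double of $\bar b$, and takes twins to twins. Indeed, in both constructions it suffices to check that one entry of the new pair is independent from the old tuple, and this is inherited. Hence planar splits go to planar splits, and it is enough to exclude these for $\bar b$, respectively for its double.

If $\Sigma$ is a locally modular minimal type, it is one-based, so all these splits are flat. If $\Sigma$ is a pure field, then, as we work over a model, each $b_i$ is inter-algebraic with a tuple from that field. Forking for such tuples is that of $\DCF_{0,m}$, so Section \ref{sec:dcf} applies. In (1), a planar split would give $\delta(\bar b)\le\frac83$ by Proposition \ref{prop:st}. In (2), each split of the double of $\bar b$ is flat or planar by Proposition \ref{prop:tri}. Since $\frac74>\frac{12}7$, Proposition \ref{prop:triangle} shows that all are flat.
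\end{proof}

\section{Reconstructing groups in any codimension}\label{sec:group}

In this section all entries of polygons realize non-forking extensions of the $\mfp_i$. Call $\kappa\geq0$ \emph{admissible} if either $\CM$ has a distal expansion and $\kappa=0$, or $T$ is superstable, the $\mfp_i$ are tame and $\kappa<\frac13$. For admissible $\kappa$, general quadrangles with $\delta\ge3-\kappa$ are abelian over any base, by Propositions \ref{prop:distal} and \ref{prop:tame}.

\subsection{Polygons and charts}

\begin{prop}\label{prop:polygon}
If $\kappa$ is admissible and $r\ge4$, then every general $r$-gon with $\delta\ge r-1-\kappa$ is abelian.
\end{prop}
\begin{proof}
Let $u=a_1a_2$ and $\xi=\Cb(u/\acl(a_3\dots a_r))$. Fix $j\in\{4,\dots,r\}$ and let $J=\{4,\dots,r\}\setminus\{j\}$. Let $\CM_1$ be the model of the base generated by $a_J$. Over it any three of $a_1,a_2,a_3,a_j$ have $\delta\ge3-\kappa$. By Lemma \ref{lem:gen} these four elements form a general quadrangle over $\CM_1$, and they are independent from $\CM_1$ over $a_J$. This quadrangle is abelian, so $\xi\subseteq\acl(u\CM_1)$. By the independence just noted, $\xi\subseteq\acl(ua_J)$.

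The elements $a_1,a_2,a_4,\dots,a_r$ are independent. Intersecting over all $j$ therefore gives $\xi\subseteq\acl(u)$. The other splits are symmetric.
\end{proof}

A \emph{chart} over an algebraically closed set $B$ for a polygon $\bar a$ with $\bar a\ind B$ is a tuple $\bar g$ of generics of a connected abelian group type-definable over $B$, such that $\sum g_i=0$ and each $g_i$ is inter-algebraic with $a_i$ over $B$.

\begin{fact}[{\cite[Theorem (F)]{CPS}}]\label{fact:F}
An abelian $r$-gon $\bar a$ with $r\geq4$ has a chart over some $B$ with $\bar a\ind B$.
\end{fact}

\begin{fact}[\cite{Zie}]\label{fact:Z}
Let $x,y,z$ be elements of a type-definable abelian group in a stable theory, pairwise independent over an algebraically closed set $B$ over which the group is defined, with $x+y+z=0$. Then $\tp(x/B)$ is the generic type of a coset of its stabilizer, which is connected.
\end{fact}

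\begin{lem}\label{lem:glue}
Let $(\bar x,w)$ and $(\bar y,w)$ be polygons with $\bar x\ind_w\bar y$, and suppose that $(\bar x,\bar y)$ is a polygon with a chart over $B$. Then $(\bar x,w)$ and $(\bar y,w)$ have charts over $B$, in the same group, whose last entries are $z$ and $-z$ for some $z$.
\end{lem}
\begin{proof}
Work over $B$. Let $(\bar g,\bar h)$ be the chart, and put $z=\sum h_j=-\sum g_i$. Then $z\in\acl(\bar x)\cap\acl(\bar y)=\acl(w)$. All but one of the $h_j$ are jointly independent from $\bar g$, so $\bar g\ind_z\bar h$. Hence $w\in\acl(\bar g)\cap\acl(\bar h)=\acl(z)$. The charts are $(\bar g,z)$ and $(\bar h,-z)$.
\end{proof}

\begin{lem}\label{lem:rigid}
Let $\bar g$ in $G$ and $\bar h$ in $G'$ be charts over $B$ for the same polygon. If $(g_1',h_1')$ realizes $\tp(g_1h_1/B)$, then $g_1-g_1'$ and $h_1-h_1'$ are inter-algebraic over $B$.
\end{lem}
\begin{proof}
The elements $(g_1,h_1)$, $(g_2,h_2)$ and $\sum_{i\ge3}(g_i,h_i)$ of $G\times G'$ are pairwise independent with sum $0$. By Fact \ref{fact:Z}, $(g_1-g_1',h_1-h_1')$ lies in the stabilizer $U$ of $\tp(g_1h_1/B)$. If $(t,0)\in U$ is independent from $(g_1,h_1)$, then $g_1+t$ is a conjugate of $g_1$ over $Bh_1$. There are only finitely many such conjugates, so $U\cap(G\times0)$ is finite. So is $U\cap(0\times G')$, and the lemma follows.
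\end{proof}

\subsection{Gluing circuits}

\begin{thm}\label{thm:group}
Let $Q$ be $k$-algebraic, and let $\bar a\in Q$ be as in Lemma \ref{lem:limit}, with $\delta(\bar a)\ge k-\kappa$. If $2\kappa$ is admissible, then $Q$ is of group type.
\end{thm}
\begin{proof}
\emph{Step 1: a matroid.} Call $I\subseteq[s]$ \emph{free} if $a_I\models\mfp_I|_{\CM_0}$. Since $Q$ is $k$-algebraic, a free set has at most $k$ elements, and $\bar a\in\acl(a_I)$ if it has exactly $k$. If $I$ is a maximal free subset of $S\subseteq[s]$, then $\delta(a_S/a_I)=0$, because the entries are general. Taking $S=[s]$ shows that every free $I$ lies in a free set $I^+$ of size $k$. Hence
\[|I|-\kappa\le\delta(a_I)\le|I|.\]
So all maximal free subsets of $S$ have size $\lceil\delta(a_S)\rceil$, and the free sets are the independent sets of a matroid.

Suppose that $I$ is free and $I\cup\{j\}$ is not. Then $\delta(a_j/a_I)=0$, so $\delta(a_{I^+\setminus I}/a_Ia_j)\ge k-|I|-\kappa$. Lemma \ref{lem:gen} gives $a_{I^+\setminus I}\ind a_Ia_j$. As $a_j\in\acl(a_{I^+})$, it follows that $a_j\in\acl(a_I)$.

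In particular, loops of the matroid are algebraic and parallel entries are inter-algebraic. Temporarily delete the loops, and keep one index from each parallel class. Then for every circuit $C$ (that is, every minimal non-free set), $a_C$ is a general polygon with $\delta(a_C)\ge|C|-1-\kappa$. Let $S$ be the union of the circuits.

\emph{Step 2: compatible charts.} Let $C,C'$ be circuits, possibly equal, and let $i\in C\cap C'$. Take a $\delta$-independent copy $a^*_{C'}$ of $a_{C'}$ over $a_i$. Then $\delta(a^*_{C'}/\bar a)\ge|C'|-2-\kappa$, so $a^*_{C'}\ind_{a_i}\bar a$ by Lemma \ref{lem:gen}. The tuple
\[(a_{C\setminus\{i\}},\ a^*_{C'\setminus\{i\}})\]
has $r=|C|+|C'|-2\ge4$ entries, each algebraic over the others, and it has $\delta\ge r-1-2\kappa$. By Lemma \ref{lem:gen} it is a general $r$-gon. By Proposition \ref{prop:polygon} and Fact \ref{fact:F} it has a chart.

Do this for all $(C,C',i)$. Choosing the parameters successively independent, we may assume that all these charts are over one set $B$, independent from $\bar a$ and from all the copies. Work over $B$ from now on. By stationarity, $a^*_{C'}$ and $a_{C'}$ have the same type over $\acl(Ba_i)$. So Lemma \ref{lem:glue} shows that $a_C$ and $a_{C'}$ have charts whose $i$-th entries are negatives of each other.

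\emph{Step 3: the subgroup.} Fix an automorphism $x\mapsto x'$ over $B$ with $\bar a'\ind\bar a$. For $i\in S$, consider $\acl(x_i-x_i')$, where $\bar x$ is a chart for a circuit through $i$. This set does not depend on the chart, by Lemma \ref{lem:rigid}. By Step 2 it does not depend on the circuit either. For each $i\in S$ choose one such entry $g_i$, lying in a group $G_i$, and put $d_i=g_i-g_i'$.

In a chart $\bar x$ for a circuit $C$ we have $\sum(x_i-x_i')=0$. Therefore $d_j\in\acl(d_{C\setminus\{j\}})$ for all $j\in C$. Let $I$ be a maximal free subset of $S$. Every $j\in S\setminus I$ lies in a circuit contained in $I\cup\{j\}$, so $d_S\in\acl(d_I)$ and $g_S\in\acl(g_I)$.

Now $g_I$ and $g_I'$ are independent generics of $\prod_{i\in I}G_i$, so $d_I$ is independent from each of them. Thus $g_S$, $-g_S'$ and $-d_S$ are pairwise independent with sum $0$. By Fact \ref{fact:Z}, $g_S$ is generic in a coset of a connected subgroup $H$ of $\prod_{i\in S}G_i$. After adding $g_S'$ to the parameters, $d_S$ is a generic of $H$, and each $d_i$ is inter-algebraic with $a_i$.

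Finally we restore the deleted indices. Let $S_0$ consist of $S$ and the indices parallel to its elements, for which we repeat the corresponding coordinate of $H$. Every other parallel class, and every loop, forms a block of its own. The blocks are independent, since each is algebraic over its part of a maximal free set.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

\subsection{Proof of Theorem (C), parts (1)--(3)}
Suppose that the stated power saving fails, and take $\bar a$ from Lemma \ref{lem:limit}. For (1) apply Theorem \ref{thm:group} with $\kappa=0$. For (2) apply it with $\kappa=\gamma<\frac16$.

In (3), fiber-algebraicity shows that any $s-1$ entries of $\bar a$ have $\delta\ge s-1-\gamma$. By Lemma \ref{lem:gen}, $\bar a$ is a general $s$-gon. If $s\ge4$, it has a chart by Proposition \ref{prop:polygon} and Fact \ref{fact:F}. If $s=3$, its double is abelian by Proposition \ref{prop:tame}(2), so $\bar a$ has a chart by Fact \ref{fact:F} and Lemma \ref{lem:glue}. A chart for $\bar a$ is a generic correspondence for $Q$. \qed

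\subsection{Proof of Theorem (C), part (4)}
We use progressions with generic generators, as do Bays and Breuillard \cite{BB} for their coarser notion of general position. To keep $\nu$ bounded, we fix the side length and let the rank grow.

Let $B$, $G$, $\bar a$ and $\bar g$ witness the correspondence, with $G$ divisible. Call $a$ an \emph{$i$-partner} of $g$ if $ag$ realizes $\tp(a_ig_i/B)$. This is a finite-to-finite relation, with all fibers of size at most some constant $C$. Fix $\bar\CF$ and $\gamma>0$. By stability there is $N_0$ such that any $F\in\CF_i$ with $F\notin\mfp_i$ contains at most $N_0$ terms of any Morley sequence of $\mfp_i$ over $B$.

Let $L,N$ be positive integers, and put $L'=2sL+1$. Take independent generics $t_1,\dots,t_{s-1}$, $h_1,\dots,h_N$ of $G$ over $B$, and let $t_s=-\sum_{i<s}t_i$. For $\lambda$ in the box $P=\{-sL,\dots,sL\}^N$ put
\[g_i(\lambda)=t_i+\sum_j\lambda_jh_j .\]
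By divisibility these are distinct for distinct $\lambda$. Let $A_i$ be the set of all $i$-partners of the elements $g_i(\lambda)$, $\lambda\in P$. Then $\bar A$ is an $n$-grid with $n=CL'^N$.

For $\lambda^1,\dots,\lambda^{s-1}\in\{1,\dots,L\}^N$ and $\lambda^s=-\sum_{i<s}\lambda^i$, the tuple $(g_i(\lambda^i))_i$ has the same type as $\bar g$ over $B$. So it gives a point of $Q\cap\bar A$, and
\[|Q\cap\bar A|\ge C^{-s}L^{N(s-1)}.\]
Fix $L$ with $L^{s-1}>L'^{\,s-1-\gamma}$. Then $|Q\cap\bar A|/n^{s-1-\gamma}\to\infty$ as $N\to\infty$.

It remains to show that $\bar A$ is in $(\bar\CF,\nu)$-general position for $\nu=CL'^{N_0}$, which does not depend on $N$. Suppose that $F\in\CF_i$ contains more than $\nu$ points of $A_i$. Then $g_i(\lambda)$ has a partner in $F$ for more than $L'^{N_0}$ vectors $\lambda\in P$. An affine subspace of dimension $j$ meets $P$ in at most $L'^{\,j}$ points, so $N_0+1$ of these vectors are affinely independent.

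The corresponding elements $g_i(\lambda)$ form the image of $(t_i,h_1,\dots,h_N)$ under a homomorphism $G^{N+1}\to G^{N_0+1}$ given by an integer matrix of full row rank. This map is onto because $G$ is divisible, so they are independent generics. Their partners in $F$ form a Morley sequence of length $N_0+1$. Hence $F\in\mfp_i$, as required.

For the last sentence of (4), note that the three theories are totally transcendental, so $G$ is definable. For each $j\geq1$ its $j$-torsion is finite. In $\DCF_{0,m}$ this follows from Fact \ref{fact:embed}. In $\CCM$ it follows from the interpretation in the $o$-minimal structure $\mathbb R_{\mathrm{an}}$ \cite{Moo} and the finiteness of $j$-torsion in abelian groups definable in $o$-minimal structures \cite{Str}. So $jG$ has the same Morley rank as $G$, and equals $G$ by connectedness. \qed

\subsection{Discussion and some applications}

\begin{proof}[Proof of Theorem (A)]
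Take $\CM=\CC$ and let each $\mfp_i$ be the generic type of the line. Then $V$ is $k$-algebraic. General position is automatic, since the finite members of a definable family have bounded size. If (1) fails, then $V$ is of group type by Theorem (C.2), and the witness $\bar a$ is generic in $V$.

Groups type-definable in $\CC$ are definably isomorphic to algebraic groups. Replacing each $G_i$ by the projection of the subgroup, we may assume that it has dimension at most one. A block $S_j$ with $j\geq1$ corresponds to the zero or the diagonal subgroup of a power of $(\CC,+)$. The locus of $\bar a$ together with the resulting group elements is the required correspondence.
\end{proof}

\begin{proof}[Proof of Theorem (B)]
Let $\mfp_i$ be the generic type of $X_i$. By quantifier elimination, the non-generic members of a definable family are contained in zero sets of differential polynomials of bounded order and degree that do not vanish on $X_i$. Conversely, such zero sets form a definable family. Now apply parts (3) and (4) of Theorem (C).
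\end{proof}

\begin{rem}
The proof of Theorem (C.3) gives more in two cases.
\begin{enumerate}
\item If tameness is witnessed by locally modular types, then planar splits do not occur. So for $s\ge4$ every $\gamma<\frac12$ works, by Proposition \ref{prop:tri}.
\item If the $\mfp_i$ are minimal, then every split is flat or planar regardless of $\delta$. Indeed, if $u$ depends on its twin $u'$, then counting ranks gives $a_3\ind uu'$, and the proof of Lemma \ref{lem:kst} shows that the split is flat. So for $s=3$ Proposition \ref{prop:triangle} allows every $\gamma<\frac27$.
\end{enumerate}
\end{rem}

Propositions \ref{prop:tri} and \ref{prop:polygon} and Theorem \ref{thm:group} show that an absolute exponent under the hypothesis of Theorem (C.1) would follow from a positive answer to the next question, which we could not settle.

\begin{prob}
Is there an absolute constant $\gamma>0$ such that, in every stable structure with a distal expansion, a general quadrangle with a planar split has $\delta\le3-\gamma$?
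\end{prob}

\begin{thebibliography}{99}

\bibitem{BaBa} S.~Barone and S.~Basu, \emph{Refined bounds on the number of connected components of sign conditions on a variety}, Discrete Comput. Geom. 47 (2012), 577--597.

\bibitem{Bays} M.~Bays, \emph{Geometric stability theory}, in Lectures in Model Theory, M\"unster Lectures in Mathematics, EMS, 2018.

\bibitem{BB} M.~Bays and E.~Breuillard, \emph{Projective geometries arising from Elekes--Szab\'o problems}, Ann. Sci. \'Ec. Norm. Sup\'er. 54 (2021), 627--681.

\bibitem{CGS} A.~Chernikov, D.~Galvin and S.~Starchenko, \emph{Cutting lemma and Zarankiewicz's problem in distal structures}, Selecta Math. 26 (2020).

\bibitem{CPS} A.~Chernikov, Y.~Peterzil and S.~Starchenko, \emph{Model-theoretic Elekes--Szab\'o for stable and o-minimal hypergraphs}, arXiv:2104.02235.

\bibitem{CS} A.~Chernikov and S.~Starchenko, \emph{Model-theoretic Elekes--Szab\'o in the strongly minimal case}, J. Math. Log. 21 (2021).

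\bibitem{ER} G.~Elekes and L.~R\'onyai, \emph{A combinatorial problem on polynomials and rational functions}, J. Combin. Theory Ser. A 89 (2000), 1--20.

\bibitem{ES} G.~Elekes and E.~Szab\'o, \emph{How to find groups? (And how to use them in Erd\H{o}s geometry?)}, Combinatorica 32 (2012), 537--571.

\bibitem{ErSz} P.~Erd\H{o}s and E.~Szemer\'edi, \emph{On sums and products of integers}, in Studies in Pure Mathematics, Birkh\"auser, 1983, 213--218.

\bibitem{FPSSZ} J.~Fox, J.~Pach, A.~Sheffer, A.~Suk and J.~Zahl, \emph{A semi-algebraic version of Zarankiewicz's problem}, J. Eur. Math. Soc. 19 (2017), 1785--1810.

\bibitem{GK} L.~Guth and N.~H.~Katz, \emph{On the Erd\H{o}s distinct distances problem in the plane}, Ann. of Math. 181 (2015), 155--190.

\bibitem{HMS} J.~Harrison, A.~Mudgal and H.~Schmidt, \emph{Uniform sum-product phenomenon for algebraic groups and Bremner's conjecture}, arXiv:2603.06483.

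\bibitem{Hru} E.~Hrushovski, \emph{On pseudo-finite dimensions}, Notre Dame J. Form. Log. 54 (2013), 463--495.

\bibitem{Kol} E.~R.~Kolchin, \emph{Differential Algebra and Algebraic Groups}, Academic Press, 1973.

\bibitem{MRWZ} M.~Makhul, O.~Roche-Newton, A.~Warren and F.~de Zeeuw, \emph{Constructions for the Elekes--Szab\'o and Elekes--R\'onyai problems}, Electron. J. Combin. 27 (2020).

\bibitem{Moo} R.~Moosa, \emph{The model theory of compact complex spaces}, in Logic Colloquium '01, Lecture Notes in Logic 20, 2005.

\bibitem{Pil96} A.~Pillay, \emph{Geometric Stability Theory}, Oxford University Press, 1996.

\bibitem{Pil97} A.~Pillay, \emph{Some foundational questions concerning differential algebraic groups}, Pacific J. Math. 179 (1997), 179--200.

\bibitem{Pil02} A.~Pillay, \emph{Model-theoretic consequences of a theorem of Campana and Fujiki}, Fund. Math. 174 (2002), 187--192.

\bibitem{RSZ3} O.~E.~Raz, M.~Sharir and F.~de Zeeuw, \emph{Polynomials vanishing on Cartesian products: the Elekes--Szab\'o theorem revisited}, Duke Math. J. 165 (2016), 3517--3566.

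\bibitem{RSZ4} O.~E.~Raz, M.~Sharir and F.~de Zeeuw, \emph{The Elekes--Szab\'o theorem in four dimensions}, Israel J. Math. 227 (2018), 663--690.

\bibitem{ST} J.~Solymosi and T.~Tao, \emph{An incidence theorem in higher dimensions}, Discrete Comput. Geom. 48 (2012), 255--280.

\bibitem{SZ} J.~Solymosi and J.~Zahl, \emph{Improved Elekes--Szab\'o type estimates using proximity}, J. Combin. Theory Ser. A 201 (2024).

\bibitem{Str} A.~Strzebonski, \emph{Euler characteristic in semialgebraic and other o-minimal groups}, J. Pure Appl. Algebra 96 (1994), 173--201.

\bibitem{Zie} M.~Ziegler, \emph{A note on generic types}, arXiv:math/0608433.

\end{thebibliography}

\end{document}
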